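# Blow-ups and orbifold resolutions preserve the astheno-Kähler condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fino and Tomassini constructed astheno-Kähler metrics on blow-ups and orbifold resolutions under the extra hypothesis $\partial\bar\partial\omega=\partial\bar\partial\omega^2=0$. We remove this hypothesis. The main tool is a flexibility theorem: a pluriclosed $(n-2,n-2)$-form that is pointwise within a dimensional constant of $\omega^{n-2}$, for some Hermitian metric $\omega$, is Aeppli cohomologous to the $(n-2)$-nd power of a smooth Hermitian metric.

## 1. Introduction

Throughout, $n\ge3$ is the complex dimension and $p=n-2$. A form is *pluriclosed* if it is $\partial\bar\partial$-closed. A Hermitian metric $\omega$ is *astheno-Kähler* if $\omega^p$ is pluriclosed [JY].

### Previous results

Fino and Tomassini [FT2, Proposition 2.4 and Theorem 2.6], extending [FT1], proved that metrics satisfying
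$$\partial\bar\partial\omega=0,\qquad \partial\bar\partial\omega^2=0\tag{1}$$
persist under blow-ups along compact submanifolds and under resolution of orbifolds. See also [C]. Condition (1) makes every power of $\omega$ pluriclosed, and it survives the addition of a closed form to $\omega$. For $n\ge4$ the astheno-Kähler condition alone does not survive this operation.

Sferruzza and Tomassini [ST] showed that the existence of a metric with $\partial\bar\partial\omega^{n-2}=\partial\bar\partial\omega^{n-3}=0$ is *not* preserved by blow-ups. Chiose and Răsdeaconu [CR] showed that being astheno-Kähler is not a bimeromorphic invariant. Alessandrini [A] proved that transverse pluriclosed forms persist under point blow-ups, but such forms need not be powers of metrics. For deformations, Sferruzza [Sf] found necessary conditions for an astheno-Kähler metric to extend.

To my knowledge, it was not known for any $n\ge4$ whether the blow-up of an astheno-Kähler manifold is astheno-Kähler, even at a point.

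### New results

**Theorem 1.** *Let $(X,\omega)$ be an astheno-Kähler manifold, $\pi:\tilde X\to X$ the blow-up along a compact complex submanifold $Y$, and $V$ a neighbourhood of $Y$. Then $\tilde X$ has an astheno-Kähler metric equal to $\pi^*\omega$ outside $\pi^{-1}(V)$.*

**Theorem 2.** *Let $(X,\omega)$ be an effective astheno-Kähler orbifold whose set $X_{\rm sing}$ of points with nontrivial isotropy is compact. Let $V$ be a neighbourhood of $X_{\rm sing}$. There are a complex manifold $\tilde X$, a proper modification $\pi:\tilde X\to X$ that is biholomorphic over $X\setminus X_{\rm sing}$, and an astheno-Kähler metric on $\tilde X$ equal to $\pi^*\omega$ outside $\pi^{-1}(V)$.*

Thus every compact astheno-Kähler orbifold has an astheno-Kähler resolution in the sense of [FT2]. The singularities need not be isolated.

For a form $\sigma$ of type $(p,p-1)+(p-1,p)$, put $D\sigma=(d\sigma)^{p,p}$. Then $D\sigma\in\operatorname{im}\partial+\operatorname{im}\bar\partial$, so $D\sigma$ is pluriclosed.

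**Theorem 3.** *There are $\delta_n,C_n>0$, depending only on $n$, with the following property. Let $(X,\omega)$ be a Hermitian manifold and $U$ a relatively compact open subset ($U=X$ is allowed if $X$ is compact). Let $\Omega$ be a smooth real $(p,p)$-form such that $\Omega-\omega^p$ has compact support in $U$ and*
$$|\Omega-\omega^p|_\omega\le\delta\le\delta_n .$$
*Then there are a smooth Hermitian metric $\omega'$ and a smooth real form $\sigma$ with*
$$(\omega')^p=\Omega+D\sigma,\qquad |\omega'-\omega|_\omega\le C_n\sqrt\delta,$$
*and with $\omega'=\omega$ and $\sigma=0$ outside $U$. If $\Omega$ is pluriclosed, $\omega'$ is astheno-Kähler.*

No bound on derivatives is assumed.

**Corollary 4.** *Let $\{X_t\}$ be a smooth family of compact complex manifolds with $X_0$ astheno-Kähler. If the Aeppli number $h_A^{p,p}(X_t)$ is constant near $0$, then $X_t$ is astheno-Kähler for small $t$. This applies whenever $X_0$ satisfies the $\partial\bar\partial$-lemma.*

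### Methods

The proof of Theorem 3 absorbs errors into the squares of fast oscillations, an idea of Nash [N] that is also central in [DS]. As in Günther's treatment of isometric embeddings [Gü], ellipticity then reduces the problem to a contraction. The resolution procedure in Section 4 adapts the divisorialification of Bergh and Rydh [B, BR] and the weighted blow-ups used for cyclic quotient singularities [F].

We use the following standard facts about pseudodifferential operators with symbols in $S^m_{1,0}$ [St, Chapter VI]. They are pseudolocal. Operators of order $0$ are bounded on $C^{k,\alpha}$ for $0<\alpha<1$, with bounds controlled by finitely many symbol seminorms. Operators of order $-1$ gain one derivative. The commutator of an operator of order $0$ with a first-order operator having scalar principal symbol has order $0$.

## 2. Proof of Theorem 3

For $n=3$ take $\omega'=\Omega$. So assume $n\ge4$ and $\delta>0$. Put
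$$F=\Omega-\omega^p,\qquad Lh=p\,\omega^{p-1}\wedge h,$$
and write $u\sim v$ if $u-v$ is in the image of $D$. In this section the constants $C$ depend only on $n$, and the constants $C_l$ only on $n$ and $l$.

### 2.1. Linear algebra

Let $\beta$ be the Euclidean Kähler form on $\mathbb C^n$.

**Lemma 5.** *(a) For every real covector $\xi\ne0$, the map*
$$\Lambda^{1,1}\oplus(\Lambda^{p,p-1}\oplus\Lambda^{p-1,p})\to\Lambda^{p,p},\qquad (h,s)\mapsto p\,\beta^{p-1}\wedge h+(i\xi\wedge s)^{p,p}$$
*is onto.*

*(b) There are finitely many real covectors $\xi_j,b_j$, with $|\xi_j|=1$, and real linear functionals $\ell_j$, such that the forms*
$$A_j=(\xi_j\wedge b_j)^{1,1},\qquad M_j=\tfrac12\tbinom p2A_j^2\wedge\beta^{p-2}$$
*satisfy $\sum M_j=-\beta^p$ and $2\sum\ell_j(u)M_j=u$ for all $u\in\Lambda^{p,p}_{\mathbb R}$.*

*Proof.* (a) The forms $(i\xi\wedge s)^{p,p}$ are exactly those that restrict to zero on the complex hyperplane $H=\ker\xi^{1,0}$. Since $\dim H=n-1$, multiplication by $\beta^{n-3}$ maps $\Lambda^{1,1}H^*$ isomorphically onto $\Lambda^{n-2,n-2}H^*$, by the linear Lefschetz theorem.

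(b) Choose nonzero forms $e_s=i\zeta_s\wedge\bar\zeta_s$ that span $\Lambda^{1,1}_{\mathbb R}$ and sum to $\beta$. For instance, take a spanning family of small such forms and diagonalize the positive remainder.

For $j=(s,t)$, the covectors $\xi_j=\zeta_s+\bar\zeta_s$ and $b_j=i(\bar\zeta_t-\zeta_t)$ give $A_j^2=-2e_s\wedge e_t$. Rescale them so that $|\xi_j|=1$ and $M_j=-e_s\wedge e_t\wedge\beta^{n-4}$. These forms sum to $-\beta^p$. They span $\Lambda^{p,p}_{\mathbb R}$, because $\beta^{n-4}:\Lambda^{2,2}\to\Lambda^{p,p}$ is an isomorphism. ∎

### 2.2. Charts and scales

Multiplying $\omega$ by a large constant $c$ and $\Omega$ by $c^p$, we may assume that $\operatorname{supp}F$ has distance at least $2$ from $X\setminus U$. On $U$ put
$$t(x)=1/\min\{1,\operatorname{dist}(x,X\setminus U)\},\qquad \rho(x)=\rho_0\,t(x)^{-2}.$$
If $U=X$, then $t\equiv1$. Let $\mu_0\ge2$ be a number to be fixed in §2.5 in terms of $n$ and $\delta$ only. The number $\rho_0>0$ is small, depending on all the data, including $\mu_0$.

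Choose a maximal family of disjoint metric balls $B(x_a,\rho(x_a)/10)$ with $x_a\in U$. Set
$$t_a=t(x_a),\qquad \rho_a=\rho(x_a),\qquad \mu_a=\mu_0t_a,\qquad \lambda_a=\mu_a^2 .$$
Fix a finite holomorphic atlas near $\bar U$. Composing its charts with affine maps gives charts $z_a$, centred at $x_a$ and onto the ball $B_{20}$, with $\omega=\rho_a^2z_a^*\beta$ at $x_a$.

We represent a form $u$ in chart $a$ by $u^{(a)}=\rho_a^{-\deg u}(z_a)_*u$. This respects wedge products. It changes $D$ only by a constant factor, which we absorb into the potentials.

For small $\rho_0$ the charts lie in $U$ and are nearly homotheties, and $\rho/\rho_a$ is nearly $1$ on chart $a$. The Vitali covering argument, Cauchy estimates and Taylor's formula give the following.

* **(C1)** The sets $z_a^{-1}(B_1)$ cover $U$. Each $U_a=z_a^{-1}(B_3)$ meets at most $C$ of the $U_b$, called its neighbours. Only finitely many $t_a$ lie below any given bound.
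* **(C2)** For neighbours, $|t_a-t_b|\le1$ and $t_a/t_b\le1.1$. The transition maps distort lengths by a factor at most $2$, and their derivatives of order $l$ are bounded by $C_l$.
* **(C3)** On $B_3$ we have $\|\omega^{(a)}-\beta\|_{C^2}\le\mu_a^{-1}$, and each derivative of $\omega^{(a)}$ is bounded independently of $a$. Also $\|F^{(a)}\|_{C^1}\le C\delta$, and $F^{(a)}=0$ unless $t_a=1$.

Choose $\chi_a$ supported in $z_a^{-1}(B_2)$, with $\sum\chi_a^2=1$ and $|\nabla^l\chi_a|\le C_l$ in chart $a$.

Let $N:[1,\infty)\to[1,\infty)$ be smooth, nondecreasing and unbounded, with $N(1)=1$ and $(N(t)\log(\mu_0t))'\le2$. Such a function can grow as slowly as we wish, and it will be fixed in §2.4. Put
$$\tau_a=\mu_a^{-N(t_a)/2}.$$
Then $\tau_a\le\mu_a^{-1/2}$, and $\tau_a/\tau_b\le e$ for neighbours. Moreover $\tau_a$ decays faster than every power of $t_a^{-1}$.

With $[\cdot]$ denoting the Hölder seminorm of exponent $1/4$, define
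$$|u|_a=\sup_{B_3}|u^{(a)}|+\lambda_a^{-1/4}[u^{(a)}]_{B_3},\qquad \|u\|=\sup_a\tau_a^{-2}|u|_a .$$
We write $u=O(\tau^i\mu^j)$ if $|u|_a\le C\tau_a^i\mu_a^j$ for all $a$. These bounds multiply under wedge products. By (C1) and (C2), a bound for a sum $\sum u_a$ with $\operatorname{supp}u_a\subset\operatorname{supp}\chi_a$ can be checked on each $u_a$ in its own chart.

Our unknown is a real $(p,p)$-form $R$ on $U$ with $\|R\|\le1$.

### 2.3. High frequencies

Let $(m(\xi),s(\xi))$ be a right inverse of the map in Lemma 5(a). We take it smooth for $\xi\neq0$, with $m$ homogeneous of degree $0$ and $s$ of degree $-1$. Fix an even real function $\psi\in C_c^\infty$ equal to $1$ near $0$.

In chart $a$, let $S_a,P_a,\Sigma_a$ be the real parts of the Fourier multiplier operators with symbols
$$\psi(\xi/\mu_a),\qquad(1-\psi(\xi/\mu_a))\,m(\xi),\qquad(1-\psi(\xi/\mu_a))\,s(\xi).$$
With $L_\beta=p\beta^{p-1}\wedge$, we have $L_\beta P_a+D\Sigma_a=1-S_a$.

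By rescaling, $P_a$ and $\mu_a\Sigma_a$ are bounded by $C$ in the norm $\sup|u|+\mu_a^{-1/4}[u]$. This norm differs from $\sup|u|+\lambda_a^{-1/4}[u]$ by a factor at most $\mu_a^{1/4}$.

Put $P=\sum\chi_aP_a\chi_a$ and $S=\sum\chi_aS_a\chi_a$. Then
$$LPu+D\Big(\sum_a\chi_a\Sigma_a\chi_au\Big)=u-Su+Ku,\tag{2}$$
where
$$Ku=\sum_a\Big(\chi_a(L-L_\beta)P_a\chi_au+(d\chi_a\wedge\Sigma_a\chi_au)^{p,p}\Big).$$
By (C3), if $u=O(\tau^2)$ then
$$Pu=O(\tau^2\mu^{1/4}),\qquad Ku=O(\tau^2\mu^{-3/4}).\tag{3}$$
The derivatives of order $l$ of the kernel of $S_a$ have $L^1$ norm at most $C_l\mu_a^l$. Hence
$$|\nabla^l(SR)^{(a)}|\le C_l\,\mu_a^l\tau_a^2\|R\|.\tag{4}$$

### 2.4. Low frequencies

We now construct an oscillation whose square supplies the term $SR$ missing from (2).

For $I=(a,j)$ choose integers $1\le\nu_I\le C$, distinct for distinct indices whose charts are equal or neighbours. This is possible by (C1). In chart $a$ set
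$$\phi_I=10^{\nu_I}\lambda_a\,\xi_j(z_a),\qquad A_I=A_j,\qquad c_I=\chi_a\big(\tau_a+\tau_a^{-1}\ell_j((SR)^{(a)})\big).$$
By (4),
$$|\nabla^lc_I|\le C_l\tau_a\mu_a^l.\tag{5}$$
Let $w_0=\sum_Ic_I\cos\phi_I\,A_I$, so that $w_0=O(\tau)$.

**The quadratic term.** Expanding the products of cosines gives
$$\tbinom p2w_0^2\wedge\omega^{p-2}=\tfrac12\tbinom p2\sum_Ic_I^2A_I^2\wedge\omega^{p-2}+Q .$$
In chart $a$, the form $Q$ is a sum of at most $C$ terms $g\cos\phi$. Here $|g|+\mu_a^{-1}|\nabla g|\le C\tau_a^2$, and $\phi$ is either $2\phi_I$ or $\phi_I\pm\phi_J$ with $I\ne J$.

By (C2) and the choice of the $\nu_I$, the lengths of $d\phi_I$ and $d\phi_J$ differ by a factor at least $2$ when $I\ne J$. Thus $|\nabla\phi|\ge\lambda_a/C$ and $|\nabla\phi|+|\nabla^2\phi|\le C\lambda_a$. One integration by parts in the convolution defining $S_a(\chi_ag\cos\phi)$, or its gradient, therefore gains a factor $\mu_a/\lambda_a$. Hence
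$$Q=O(\tau^2),\qquad SQ=O(\tau^2\mu^{-1}).\tag{6}$$

By Lemma 5(b), in chart $a$,
$$\sum_jc_{(a,j)}^2M_j=\chi_a^2\Big(-\tau_a^2\beta^p+SR+\tau_a^{-2}\sum_j\ell_j(SR)^2M_j\Big).$$
Put $\kappa=\sum\chi_a^2\tau_a^2$. Using (C3) and (4), we obtain
$$\tbinom p2w_0^2\wedge\omega^{p-2}=-\kappa\omega^p+SR+Q+\mathcal E_1,\qquad \|\mathcal E_1\|\le C(\|R\|^2+\mu_0^{-1}).\tag{7}$$

**The linear term.** Fix $I=(a,j)$ and put
$$\mathcal A_0=c_IA_j,\qquad \mathcal B_0=ip\,10^{-\nu_I}c_I\,b_j\wedge\omega^{p-1},\qquad \mathcal B_{-1}=0.$$
These solve the case $l=0$ of
$$L\mathcal A_l+(i10^{\nu_I}\xi_j\wedge\mathcal B_l)^{p,p}=-D\mathcal B_{l-1}.$$
For $l\ge1$, let $(\mathcal A_l,\mathcal B_l)$ be the pointwise solution of least norm. It exists by Lemma 5(a), applied to $\omega$.

The forms $\mathcal A_l,\mathcal B_l$ are obtained from $c_I$ by linear differential operators of order at most $l$. By (C3) and (5), there are constants $\Lambda_q$, independent of $I$, $R$ and $N$, such that
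$$|\nabla^i\mathcal A_l|+|\nabla^i\mathcal B_l|\le\Lambda_q\tau_a\mu_a^{l+i}\qquad(l<q,\ i\le q+1).\tag{8}$$
Moreover $\Lambda_1\le C$.

Now fix $N$ growing so slowly that $q_a=\lceil N(t_a)\rceil$ satisfies $\Lambda_{q_a}\le\mu_a^{1/4}$ whenever $q_a\ge2$. Define
$$w_I=\operatorname{Re}\Big(e^{i\phi_I}\sum_{0\le l<q_a}\lambda_a^{-l}\mathcal A_l\Big),\qquad \sigma_I=\operatorname{Re}\Big(e^{i\phi_I}\sum_{0\le l<q_a}\lambda_a^{-l-1}\mathcal B_l\Big),$$
and $w=\sum_Iw_I$. The recursion telescopes to
$$Lw_I+D\sigma_I=\operatorname{Re}\big(e^{i\phi_I}\lambda_a^{-q_a}D\mathcal B_{q_a-1}\big).$$
Let $\mathcal E_2$ be the sum over $I$ of the right-hand sides. Since $\mu_a^{-q_a}\le\tau_a^2\le\tau_a\mu_a^{-1/2}$, estimate (8) gives
$$w-w_0=O(\tau\mu^{-3/4}),\qquad Lw\sim\mathcal E_2,\qquad \mathcal E_2=O(\tau^2\mu^{-1/4}).\tag{9}$$

### 2.5. The fixed point

Set
$$h=\frac\kappa p\,\omega+P(R-Q),\qquad \omega_R=\omega+w+h,$$
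and define $\mathcal E_3$ by
$$\omega_R^p=\omega^p+Lw+Lh+\tbinom p2w_0^2\wedge\omega^{p-2}+\mathcal E_3 .$$
By (3), (6) and (9), we have $w-w_0+h=O(\tau\mu^{-1/4})$. The binomial formula then gives $\mathcal E_3=O(\tau^2\mu^{-1/4})$.

By (2),
$$Lh\sim\kappa\omega^p+R-Q-SR+SQ+K(R-Q).$$
Combining this with (7) and (9), the terms $\kappa\omega^p$, $Q$ and $SR$ cancel. We get
$$\omega_R^p\sim\omega^p+R+\mathcal E(R),\qquad \mathcal E(R)=\mathcal E_1+\mathcal E_2+\mathcal E_3+SQ+K(R-Q),\tag{10}$$
and
$$\|\mathcal E(R)\|\le C(\|R\|^2+\mu_0^{-1/4})\qquad\text{for }\|R\|\le1.\tag{11}$$

The map $\mathcal E$ is a polynomial of degree at most $2p$ in $R$. Let $\|R\|\le\varepsilon\le\frac12$ and $\|R'\|=\varepsilon$. The derivative at $0$ of the polynomial $s\mapsto\mathcal E(R+sR')$ is bounded by $C$ times its supremum on $[-1,1]$. Therefore
$$\|\mathcal E'(R)\|\le C(\varepsilon+\mu_0^{-1/4}/\varepsilon).$$
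Fix $\varepsilon=\varepsilon(n)$ small. For $\mu_0$ larger than a dimensional constant, we then have
$$\|\mathcal E(R)\|\le\varepsilon/2,\qquad\|\mathcal E'(R)\|\le1/2\qquad\text{for }\|R\|\le\varepsilon.\tag{12}$$

By (C3), $\|F\|\le C'\delta\mu_0$ with $C'=C'(n)$. Take $\mu_0=\varepsilon/(2C'\delta)$, which is large enough if $\delta\le\delta_n$. Then $R\mapsto F-\mathcal E(R)$ is a contraction of the closed $\varepsilon$-ball. Let $R_*$ be its fixed point and put $\omega'=\omega_{R_*}$.

By (10), $(\omega')^p=\Omega+D\sigma$ on $U$, where
$$\sigma=-\sum_I\sigma_I-\sum_a\chi_a\Sigma_a\chi_a(R_*-Q).$$
Also $|\omega'-\omega|_\omega\le C\mu_0^{-1/2}\le C_n\sqrt\delta$. In particular $\omega'>0$ if $\delta_n$ is small.

### 2.6. Smoothness, including at $\partial U$

Call a form $u$ on $U$ *$k$-flat* if
$$\sup_a\,t_a^M\|u^{(a)}\|_{C^{k,1/4}(B_3)}<\infty\quad\text{for every }M,$$
and *flat* if this holds for all $k$. Undoing the rescaling costs only powers of $t_a$. So a flat form extends by zero to a smooth form on $X$.

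Freeze the $c_I$ at their values for $R_*$. By (4), (5), (8), and because $q_a\to\infty$ as $t_a\to\infty$, the forms $w_0$, $w$, $\sum\sigma_I$, $\kappa$, $Q$, $\mathcal E_1$ and $\mathcal E_2$ are flat. The symbols in §2.3 are bounded in $S^0_{1,0}$ uniformly in $a$, so the operators there preserve $k$-flatness. It therefore suffices to prove that $R_*$ is flat.

With the $c_I$ frozen, $\mathcal E$ becomes a map
$$\mathcal E_*(R)=KR+\sum_{i=0}^pg_i\wedge(PR)^i .$$
Here $g_0$ is flat, and each derivative of $g_i^{(a)}$ is bounded independently of $a$. The proof of (11) gives $\|\mathcal E_*(R)\|\le C(\varepsilon^2+\mu_0^{-1/4})$ for $\|R\|\le1$. We may thus assume that the constants were chosen so that (12) also holds for $\mathcal E_*$.

The iterates $R_0=0$, $R_{m+1}=F-\mathcal E_*(R_m)$ are smooth and converge to $R_*$. They are $0$-flat uniformly in $m$. Suppose that they are $(k-1)$-flat uniformly in $m$.

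Fix a cutoff $\tilde\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Let $\mathcal D$ be a product of $k$ operators $\tilde\chi\,\partial/\partial x_i$, acting on coefficients in chart $a$. Then
$$\mathcal DR_{m+1}=-\mathcal E_*'(R_m)\,\mathcal DR_m+Z_m .$$
By the Leibniz rule, $Z_m$ is the sum of $\mathcal D(F-g_0)$ and of products, with uniformly bounded smooth coefficients, of one or more factors $T\mathcal D'R_m$. Here $\mathcal D'$ has order at most $k-1$. The operator $T$ is $P$, $K$ or an iterated commutator of these with the $\tilde\chi\,\partial/\partial x_i$, so it has order $0$, with bounds uniform in $a$.

The form $Z_m$ is supported in $U_a$ and its neighbours. By the inductive hypothesis, for every $M$ there is $c_M$, independent of $a$ and $m$, with $\|Z_m\|\le c_M\tau_a^{-2}t_a^{-M}$. By (12), $\|\mathcal DR_m\|\le2c_M\tau_a^{-2}t_a^{-M}$ for all $m$. Hence
$$|\mathcal DR_m|_a\le2c_Mt_a^{-M}.$$
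Passing to the unweighted Hölder norm costs only $\lambda_a^{1/4}$, and the sets $z_a^{-1}(B_1)$ cover $U$. So the $R_m$ are $k$-flat uniformly in $m$. By induction $R_*$ is flat, and Theorem 3 is proved. ∎

## 3. Approximate solutions

A *pair* on a complex orbifold consists of a smooth Hermitian metric $\omega$ and a smooth real pluriclosed $(p,p)$-form $\Omega$. Its *defect* is $\sup|\Omega-\omega^p|_\omega$. We normalize $d^c$ so that $dd^c\log|s|^2$ is the current of integration over $\{s=0\}$.

**Lemma 6.** *Let $\Omega$ be a Hölder continuous real $(p,p)$-form on an orbifold, pluriclosed as a current and smooth outside a compact subset of an open set $V$. Then $\Omega$ is a uniform limit of smooth real pluriclosed forms that equal $\Omega$ outside a compact subset of $V$.*

*Proof.* For $\xi=\zeta+\bar\zeta\neq0$, the kernel of $\zeta\wedge\bar\zeta\wedge$ on $\Lambda^{p,p}$ is the image of $s\mapsto(\xi\wedge s)^{p,p}$. Splitting this exact sequence of symbols gives Fourier multipliers $\Sigma,T,S$ on $\mathbb C^n$, of orders $-1,-2,-\infty$, with
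$$1=D\Sigma+T\,dd^c+S.$$
Apply this to a cutoff of $\Omega$ in a chart. By pseudolocality, on a smaller ball $\Omega$ is the sum of $D\sigma$ and a smooth form, where $\sigma\in C^{1,\alpha}$ is smooth wherever $\Omega$ is. We may take $\sigma$ real and invariant under the local group.

Let $\sigma'$ be a smooth real invariant $C^1$-approximation of $\sigma$, and let $\chi$ be an invariant cutoff in that ball. The form $\Omega+D(\chi(\sigma'-\sigma))$ is Hölder, pluriclosed and uniformly close to $\Omega$. It is smooth in the interior of $\{\chi=1\}$ and wherever $\Omega$ was smooth. Finitely many such steps prove the lemma. ∎

### 3.1. Weighted blow-ups

Let $Y$ be a compact connected suborbifold of $X$, of dimension $m$ and codimension $k\ge1$. Let $a_1,\dots,a_k$ be positive integers, and write $s^aw=(s^{a_1}w_1,\dots,s^{a_k}w_k)$. Suppose that $Y$ is covered by charts $(z,y)\in\mathbb C^k\times\mathbb C^m$ in which $Y=\{z=0\}$. Suppose also that all coordinate changes, including the local group actions, satisfy
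$$s^{a_i}\ \text{ divides }\ z_i'(s^aw,y)\quad\text{for each }i.\tag{13}$$

Consider the quotients
$$\{(s,w,y):w\ne0\}/\mathbb C^*,\qquad \lambda\cdot(s,w,y)=(\lambda^{-1}s,\lambda^aw,y),$$
mapping to the charts by $\pi(s,w,y)=(s^aw,y)$. By (13), coordinate changes lift by $s'=s$ and $w_i'=s^{-a_i}z_i'$. So these quotients, divided by the local groups, glue with $X\setminus Y$ to form the *weighted blow-up* $\pi:\hat X\to X$.

The divisor $E=\{s=0\}$ is a smooth suborbifold. In charts, the fibres of $E\to Y$ are weighted projective spaces of dimension $k-1$. If all $a_i=1$, then (13) is automatic and $\pi$ is the ordinary blow-up. Only this case is needed for Theorem 1.

**Proposition 7.** *Let $(\omega,\Omega)$ be a pair on $X$ of defect $\delta$, let $V$ be a neighbourhood of $Y$, and let $\delta'>\delta$. Then $\hat X$ has a pair of defect less than $\delta'$ that equals $\pi^*(\omega,\Omega)$ outside a compact subset of $\pi^{-1}(V)$.*

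*Proof.* We often omit $\pi^*$.

**Step 1: a potential.** In a chart define $v(z)$ by $\sum|z_i|^2e^{-a_iv}=1$. Then $v(s^aw)=\log|s|^2+v(w)$. Differentiating twice shows that on $\ker\partial v$ the form $dd^cv$ is a positive multiple of $\sum e^{-a_iv}\,i\,dz_i\wedge d\bar z_i$. So it induces a Kähler form on the weighted projective space.

Average these functions over the local groups, and patch them with cutoffs on $X$ that sum to $1$ near $Y$. We get a function $u$, compactly supported in $\pi^{-1}(V)$, such that $u-\log|s|^2$ is smooth in charts along $E$. Thus
$$dd^cu=\theta+[E],$$
where $\theta$ is smooth, closed, and positive on the fibres of $E\to Y$.

At points of $E$, the form $dd^ce^u$ is a positive multiple of $i\,ds\wedge d\bar s$. Also $\ker d\pi\cap\ker ds$ is the tangent space of the fibre. After adding to $u$ a large multiple of $e^u$, cut off away from $E$, we may therefore assume that $\theta$ is positive on $\ker d\pi$.

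**Step 2: the size of the fibres.** Choose a smooth function $f>0$ on $X$ as follows. If $m\le1$ or $k=1$, take $f=1$. Otherwise require that $f^{k-1}\omega^{m-1}$ restrict to a pluriclosed form on $Y$. This is possible by Gauduchon's theorem [Ga], which says that on a compact Hermitian $m$-fold some positive function times $\omega^{m-1}$ is pluriclosed.

Its proof applies to orbifolds. The operator $v\mapsto dd^cv\wedge\omega^{m-1}/\omega^m$ on $Y$ has index $0$ and kernel the constants. So the kernel of its adjoint is spanned by one function. By the maximum principle the range contains no positive function, so this function does not change sign. By the strong maximum principle it has no zeros.

Put $G_j=f^j\omega^{p-j}$ for $1\le j\le p$. Then
$$\text{the pullback of }dd^cG_j\text{ to }Y\text{ vanishes if }j<k.\tag{14}$$
Indeed, $dd^cG_j$ has bidegree $(q,q)$ with $q=m+k-1-j$. This exceeds $m$ unless $j=k-1$, and in that case (14) is the choice of $f$.

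Let $\omega_t=\pi^*\omega+tf\theta$. By compactness, $\omega_{t_0}>0$ for some $t_0>0$. For $0<t\le t_0/2$ we have
$$\omega_t=(1-t/t_0)\,\pi^*\omega+(t/t_0)\,\omega_{t_0}.$$
Consequently:

* a fixed continuous $l$-form on $\hat X$ has $\omega_t$-norm $O(t^{-l/2})$ on compact sets;
* $|\pi^*\gamma|_{\omega_t}\le(1-t/t_0)^{-l/2}|\gamma|_\omega$ for every $l$-form $\gamma$ on $X$.

We will find Hölder real pluriclosed forms $\Theta_j$, independent of $t$ and compactly supported in $\pi^{-1}(V)$, such that
$$t^j\,|\Theta_j-\theta^j\wedge G_j|_{\omega_t}=O(t^{1/2}).\tag{15}$$

**Step 3: the case $j<k$.** Let $G=G_j$ and $\Gamma=dd^cG$. By (14), at points of $Y$ we can write locally $\Gamma=\sum(dz_i\wedge\alpha_i+d\bar z_i\wedge\bar\alpha_i)$. Patch the forms $\sum z_i\alpha_i$ by averaging and a partition of unity. This gives a form $\gamma$, again locally of the shape $\sum z_i\alpha_i$, such that
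$$\Gamma'=\Gamma-\partial\gamma-\bar\partial\bar\gamma$$
vanishes at every point of $Y$. Set
$$H=-u\Gamma'+\partial u\wedge\gamma+\bar\partial u\wedge\bar\gamma .$$

Since $\Gamma'$ vanishes along $Y$, the form $u\Gamma'$ is Hölder on $\hat X$, and its $\omega_t$-norm is bounded uniformly in $t$. Since $s$ divides $z_i$, each $z_i\partial u$ is a smooth $1$-form. Hence $H$ is Hölder and $|H|_{\omega_t}=O(t^{-1/2})$.

As currents,
$$u\Gamma+H=\partial(u\gamma)+\bar\partial(u\bar\gamma),$$
$$\partial\bar\partial u\wedge G-u\,\partial\bar\partial G=\partial(\bar\partial u\wedge G)+\bar\partial(u\,\partial G).$$
So $(\theta+[E])\wedge G+H$ is pluriclosed. Moreover $dd^c([E]\wedge G)=[E]\wedge\pi^*\Gamma=0$ by (14). Therefore
$$\Theta_j=\theta^{j-1}\wedge(\theta\wedge G+H)$$
is pluriclosed. It satisfies (15), since $|\theta^{j-1}|_{\omega_t}=O(t^{1-j})$.

**Step 4: the case $j\ge k$.** The preimage of a small coordinate polydisc retracts onto a point or onto a weighted projective space of dimension $k-1$. Its real cohomology in degree $2j$ therefore vanishes.

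So there are finitely many open sets $W_\nu\subset V$ covering $\pi(\operatorname{supp}\theta)$, and smooth real $(2j-1)$-forms $\Xi_\nu$ with $d\Xi_\nu=\theta^j$ on $\pi^{-1}(W_\nu)$. Choose $\psi_\nu\in C_c^\infty(W_\nu)$ with sum $1$ on $\pi(\operatorname{supp}\theta)$. Put
$$\Theta_j=\Big(d\sum_\nu\psi_\nu G_j\wedge\Xi_\nu\Big)^{p,p}=\theta^j\wedge G_j+\sum_\nu\big(d(\psi_\nu G_j)\wedge\Xi_\nu\big)^{p,p}.$$
This form is pluriclosed. It satisfies (15), because $d(\psi_\nu G_j)$ is a pullback and $|\Xi_\nu|_{\omega_t}=O(t^{-j+1/2})$.

**Step 5: conclusion.** The form $\Omega_t=\pi^*\Omega+\sum_{j=1}^p\binom pjt^j\Theta_j$ is Hölder and pluriclosed. By (15) and the binomial expansion of $\omega_t^p$,
$$|\Omega_t-\omega_t^p|_{\omega_t}\le(1-t/t_0)^{-p}\delta+O(t^{1/2}).$$
Fix a small $t$ and apply Lemma 6. ∎

**Proof of Theorem 1.** We may assume that $V$ is open and relatively compact. The pair $(\omega,\omega^p)$ has defect $0$. Applying Proposition 7 to each component of $Y$ gives a pair on $\tilde X$ of defect less than $\delta_n$, unchanged outside a compact subset of $\pi^{-1}(V)$. Apply Theorem 3 with $U=\pi^{-1}(V)$. ∎

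### 3.2. Removing isotropy along a divisor

Let $E$ be a compact smooth divisor in an orbifold $\hat X$. Near $E$ use charts $(s,y)$ with $E=\{s=0\}$, in which the local group acts linearly on $s$ and $y$ separately. Suppose that all these groups contain the group $\mathbb Z_r$ of rotations of $s$, where $r\ge2$.

Let $\tilde X$ be the orbifold on the same complex space with charts $(x,y)=(s^r,y)$ and with the local groups divided by $\mathbb Z_r$. Smooth forms on $\tilde X$ are smooth on $\hat X$.

**Proposition 8.** *Let $(\omega,\Omega)$ be a pair on $\hat X$ of defect $\delta<\delta'$. Then $\tilde X$ has a pair of defect less than $\delta'$ that equals $(\omega,\Omega)$ outside an arbitrarily small neighbourhood of $E$.*

*Proof.* We work near $E$. By $\mathbb Z_r$-invariance, at points of $E$ we have
$$\omega=\omega_E+\eta,\qquad \Omega=\Omega_E+\eta\wedge\Psi_E,$$
where $\eta$ is a positive multiple of $i\,ds\wedge d\bar s$ and $\omega_E,\Omega_E,\Psi_E$ are forms on $E$. Extend $\omega_E$ and $\Psi_E$ to smooth real forms $\omega_1$ and $\Psi$ on $\tilde X$, of the same bidegrees.

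Using a suitable Hermitian metric on $\mathcal O_{\tilde X}(E)$, choose a function $\varphi$ with $dd^c\varphi=\eta$ at points of $E$. We take it locally of the form $H(x,y)|x|^{2/r}$, with $H>0$ smooth. Then
$$\Phi=\Omega-D(d^c\varphi\wedge\Psi)$$
is smooth on $\hat X$ and equals $\Omega_E$ at points of $E$.

*Claim: $\Phi=\Phi'+D\sigma$, where $\sigma$ is real and smooth on $\hat X$, $\sigma=O(|s|^2)$, and $\Phi'$ is Hölder on $\tilde X$.*

By a partition of unity we may work in one chart. Expand the coefficients of $\Phi$ in $s,\bar s$, with remainder $O(|s|^{2r})$. A term of the expansion containing $ds$ has the form $s^b\bar s^c\,ds\wedge\gamma$, where $b+c\ge1$, and $\gamma$ contains no $ds$ and has coefficients depending only on $y$. This term equals
$$\tfrac1{b+1}\big(\partial(s^{b+1}\bar s^c\gamma)-s^{b+1}\bar s^c\,\partial\gamma\big).$$
This removes $ds$ modulo the image of $D$, with a potential that is $O(|s|^2)$. The conjugate operation then removes $d\bar s$.

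Cut off the potentials in $s$, take real parts, and average over the local group. What remains is a smooth invariant form whose terms containing $ds$ or $d\bar s$ are $O(|s|^{2r})$. Its coefficients in the coframe $dx,dy$ are invariant Lipschitz functions of $(s,y)$, hence Hölder functions of $(x,y)$. This proves the claim. Since $D\sigma=O(|s|)$, the form $\Phi'$ restricts to $\Omega_E$ on $E$.

Choose a smooth function $\vartheta$ on $[0,\infty)$ with $\vartheta(t)=t$ for $t\ge1$, with $t\vartheta'(t)=t^r$ near $0$, and with $(t\vartheta')'>0$ for $t>0$. Then $\varphi_\epsilon=\epsilon^2\vartheta(\varphi/\epsilon^2)$ is smooth on $\tilde X$. Let $\chi_\epsilon=\chi(\varphi/\epsilon^2)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define
$$\omega_\epsilon=\chi_\epsilon(\omega_1+dd^c\varphi_\epsilon)+(1-\chi_\epsilon)\,\omega,$$
$$\Omega_\epsilon=\Omega+D\big(d^c(\varphi_\epsilon-\varphi)\wedge\Psi-\chi_\epsilon\sigma\big).$$

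On $\{\varphi\le\epsilon^2\}$ we have $\Omega_\epsilon=\Phi'+D(d^c\varphi_\epsilon\wedge\Psi)$. So on $\tilde X$ the form $\omega_\epsilon$ is smooth and $\Omega_\epsilon$ is Hölder. The latter is pluriclosed on $\tilde X$, because it is pluriclosed on $\hat X$ and test forms pull back.

On $\{\varphi\ge\epsilon^2\}$ the new forms differ from $\omega$ and $\Omega$ by $O(\epsilon)$ in the $\omega$-norm.

On $\{\varphi\le\epsilon^2\}$ use the bounded variable $x'=x/\epsilon^r$ and the coframe $e=\epsilon\,dx'$, $dy$. Note that $dx=\epsilon^{r-1}e$. As $\epsilon\to0$, the functions $\epsilon^{-2}\varphi_\epsilon$ of $(x',y)$ converge smoothly to a function that is strictly subharmonic in $x'$. In this coframe, therefore,
$$d^c\varphi_\epsilon=O(\epsilon),\qquad dd^c\varphi_\epsilon=\eta_\epsilon+O(\epsilon),$$
where $\eta_\epsilon$ is $ie\wedge\bar e$ times a function bounded between two positive constants. Hence, uniformly,
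$$\omega_\epsilon=\omega_E+\eta_\epsilon+o(1),\qquad\Omega_\epsilon=\Omega_E+\eta_\epsilon\wedge\Psi_E+o(1).$$
Rescaling the normal line identifies the leading terms with $(\omega,\Omega)$ at $(0,y)$. So $\omega_\epsilon>0$ for small $\epsilon$, and $|\Omega_\epsilon-\omega_\epsilon^p|_{\omega_\epsilon}\le\delta+o(1)$. Fix a small $\epsilon$ and apply Lemma 6. ∎

## 4. Resolutions and deformations

**Lemma 9.** *An effective complex orbifold with $X_{\rm sing}$ compact can be turned into a manifold by finitely many operations of the kinds in §3.1 and §3.2, with compact centres lying over $X_{\rm sing}$.*

*Proof.* Write $G_x$ for the isotropy group at $x$.

**Step 1: embedding the isotropy groups in a torus.** Consider a finite family of orbifold line bundles, initially empty. Let $K_x\subset G_x$ be the kernel of the action on their fibres. In a linear chart at $x$ we have $K_{x'}=K_x\cap G_{x'}$.

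If $\max|K_x|>1$, the locus where the maximum is attained is therefore a compact suborbifold, given near each of its points $x$ by $\operatorname{Fix}(K_x)$. Blow it up, pull back the family, and add $\mathcal O(-E)$ to the family.

At the point given by a normal vector $v\ne0$, the new kernel is $\{g\in K_x:gv=v\}$. This is a proper subgroup of $K_x$, since $K_x$ fixes no nonzero normal vector. After finitely many steps all kernels are trivial. The bundles then embed every $G_x$ in a fixed torus $T=(\mathbb C^*)^l$, compatibly with charts.

**Step 2: lowering their orders.** Suppose that $\max|G_x|>1$. The locus $Z$ where this maximum is attained is a compact suborbifold. It has finitely many components, and $G_x\subset T$ is constant on each. Choose $g\ne1$ in one of these groups, let $r$ be its order, and put $\zeta=e^{2\pi i/r}$.

The set $Y=\{x:g\in G_x\}$ is a compact suborbifold. Each component of $Z$ lies in $Y$ or is disjoint from it, and at least one lies in $Y$.

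Near $x\in Y$, diagonalize $G_x$. Then $g$ acts by $(z,y)\mapsto(\zeta^{a_i}z_i,y)$ with $0<a_i<r$. The weights, suitably ordered, are constant along each component of $Y$. Coordinate changes commute with $g$. So every monomial $z^b$ occurring in $z_i'$ satisfies $\sum a_jb_j\equiv a_i \pmod r$, and hence $\sum a_jb_j\ge a_i$. This is (13).

Let $\hat X$ be the resulting weighted blow-up. Its chart $\{w_i=1\}$ has the group
$$\{(\lambda,h)\in\mathbb C^*\times G_x:\lambda^{a_i}h_i=1\},$$
where $h_i$ is the eigenvalue of $h$ on $z_i$. This group has order $a_i|G_x|$. It contains $\hat g=(\zeta^{-1},g)$, which multiplies $s$ by $\zeta$ and fixes $w$ and $y$. So §3.2 applies. The charts of the resulting orbifold $\tilde X$ over $x$ have groups of order
$$a_i|G_x|/r<|G_x|.$$
Nothing changes away from $Y$. Thus either the maximal order drops, or the number of components of $Z$ drops.

It remains to check that the step can be repeated. The pulled-back bundles and $\mathcal O(-E)$ embed the isotropy groups of $\hat X$ in $\mathbb C^*\times T$. A character of the torus $T'=(\mathbb C^*\times T)/\langle\hat g\rangle$ defines a tensor product of these bundles on which $\hat g$ acts trivially. That bundle descends to $\tilde X$.

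A basis of such characters embeds the isotropy groups of $\tilde X$ in $T'$. Along $E$ this holds by construction. Away from $E$ it holds because $\{1\}\times T$ meets $\langle\hat g\rangle$ trivially. So the step can be repeated, and the process ends with trivial isotropy. ∎

**Proof of Theorem 2.** Assume that $V$ is open and relatively compact. Let $\pi:\tilde X\to X$ be given by Lemma 9. Start with the pair $(\omega,\omega^p)$, of defect $0$, and apply Proposition 7 or 8 at each of the finitely many steps. This gives a pair on the manifold $\tilde X$ of defect less than $\delta_n$, equal to $\pi^*(\omega,\omega^p)$ outside a compact subset of $\pi^{-1}(V)$. Apply Theorem 3 with $U=\pi^{-1}(V)$. ∎

**Proof of Corollary 4.** Extend the astheno-Kähler metric to a smooth family of Hermitian metrics $\omega_t$. Aeppli cohomology is represented by the kernel of an elliptic Laplacian [Sc], so $\omega_0^p=\Theta_0+D\sigma_0$ with $\Theta_0$ real and harmonic.

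These kernels have constant dimension, so they form a smooth vector bundle [KS]. Hence $\Theta_0$ extends to a smooth family of real pluriclosed forms $\Theta_t$. Extend $\sigma_0$ to a smooth family $\sigma_t$ of real forms of type $(p,p-1)+(p-1,p)$ on $X_t$. The defect of the pair $(\omega_t,\Theta_t+D_t\sigma_t)$ tends to $0$, so Theorem 3 applies for small $t$.

The $\partial\bar\partial$-lemma persists under small deformations [AT]. On manifolds satisfying it, the Aeppli numbers equal the Hodge numbers. These are upper semicontinuous and sum to the Betti numbers, so they are locally constant. ∎
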